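\documentclass[10pt]{article}
\usepackage{times,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent\textbf{Proof:}}{\hfill$\Box$\bigskip}

\newcommand{\E}{\mathop{\mathbf{E}}}
\renewcommand{\Pr}{\mathop{\mathbf{Pr}}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\CalT}{\mathcal{T}}
\newcommand{\CalD}{\mathcal{D}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\supp}{\mathrm{supp}}

\begin{document}
\title{Shearer's inequality holds for decision trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shearer's inequality, with the H\"older and Chernoff bounds that follow from it,
concerns functions that each look at a fixed set of variables. We extend it to
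decision trees, where that set depends on the input. Let $\nu$ be any
distribution and $\mu$ any product measure. If on every input each variable is
read by at least $k$ of the trees $T_1,\dots,T_m$, then the entropies of their
leaves add up to at least $k\,H(\nu)$. If on every input each variable is read by
at most $k$ of them, then
\[
\sum_{j=1}^m \KL(\nu_{T_j}\|\mu_{T_j})\le k^2\,\KL(\nu\|\mu),
\]
where $\nu_T$ denotes the law of the leaf of $T$. Neither bound depends on the
depth of the trees, and a version for randomized trees replaces $k^2$ by
$O(k\log n)$. As an application we show that a randomized algorithm with $r$
rounds of queries needs $n/(O(\log n))^{2r-1}$ queries to compute any nonconstant
monotone transitive function of $n$ variables. Thus the Yao--Karp conjecture, that
monotone properties of $v$-vertex graphs need $\Omega(v^2)$ randomized queries,
holds up to a polylogarithmic factor for a constant number of rounds, and up to a
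factor $v^{o(1)}$ for $o(\log v/\log\log v)$ rounds. For unrestricted algorithms
we do not improve the $\Omega(v^{3/2})$ bound of Sun and Wang.
\end{abstract}

\section{Introduction}

\subsection{Motivation.}
Two questions meet in this paper.

The first is how much a decision tree can gain from randomness. O'Donnell, Saks,
Schramm and Servedio~\cite{OSSS} (``OSSS'') bounded the variance of a boolean
function by $\sum_i\delta_i\,\mathbf{Inf}_i(f)$, where $\delta_i$ is the
probability that the $i$th variable is read. They deduced that nonconstant
monotone transitive functions of $n$ variables cost $\Omega(n^{2/3})$ queries.
Here $\delta_i$ is averaged over the input, and such averages can be very small:
Benjamini, Schramm and Wilson~\cite{BSW} compute a balanced monotone function
with every $\delta_i=O(n^{-1/3}\log n)$. In their examples, independent runs on
the \emph{same} input are drawn to the same few variables. One would like to know
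what an algorithm can learn when this does not happen, and how quickly it can be
made to happen.

The second question concerns \emph{read-$k$ families}. These are collections of
functions of independent variables in which no variable affects more than $k$
functions. By Shearer's inequality~\cite{CGFS} such a family behaves much like an
independent one~\cite{Finner,GLSS}. Now suppose the functions are computed by
decision trees, and assume only that \emph{on each input} no variable is read by
more than $k$ trees. Every function may then depend on every variable. Does the
family still behave like an independent one?

We show that it does, and we use this to answer the first question. An algorithm
learns almost nothing about a fixed feature of its input unless many of its runs
read a common variable, and the probability of such agreement grows by at most a
polylogarithmic factor per round of queries.

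\subsection{The main theorem for boolean functions.}
Our results hold on arbitrary finite product spaces, but we first state them on
$\bits^n$. Let $\mu$ be a product measure of full support and let $\nu$ be any
distribution. For a deterministic decision tree (DDT) $T$, write $\nu_T$ for the
law of the leaf reached by an input drawn from $\nu$. Entropy $H$ and relative
entropy $\KL$ are in nats, and $d(a\|q)$ is the relative entropy between coins of
biases $a$ and $q$.

\begin{theorem}\label{thm:forest}
Let $T_1,\dots,T_m$ be DDTs.
\begin{itemize}
\item[(a)] If on every input in $\supp\,\nu$ each variable is read by at least $k$
of the trees, then $\sum_j H(\nu_{T_j})\ge k\,H(\nu)$.
\item[(b)] If on every input in $\supp\,\nu$ each variable is read by at most $k$
of the trees, then $\sum_j \KL(\nu_{T_j}\|\mu_{T_j})\le k^2\,\KL(\nu\|\mu)$.
\end{itemize}
\end{theorem}

A randomized decision tree (RDT) $\CalT$ is a distribution over DDTs. We need the
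probability of reading a variable \emph{on a given input}, and the expected cost:
\[
\delta_i(x)=\Pr_{T\sim\CalT}[\,T\text{ reads the $i$th variable on input }x\,],
\qquad
\Delta^\nu=\E_{x\sim\nu}\sum_{i=1}^n\delta_i(x).
\]

\begin{theorem}\label{thm:rdt}
Let $0<\eta<1$, and suppose that $\delta_i(x)\le\eta$ for all $i$ and all
$x\in\supp\,\nu$. Then for every integer $L\ge2$,
\[
\E_{T\sim\CalT}\KL(\nu_T\|\mu_T)\le 9L\eta\,\KL(\nu\|\mu)+34\cdot 9^{-L}\Delta^\nu .
\]
\end{theorem}

Call $T_1,\dots,T_m$ an \emph{adaptive read-$k$ family} if on every input each
variable is read by at most $k$ of the trees. Such families obey a Chernoff bound.

\begin{corollary}\label{cor:chernoff}
Let $Y_1,\dots,Y_m\in\{0,1\}$ be computed by an adaptive read-$k$ family, let
$q=\frac1m\sum_j\E_\mu[Y_j]$, and let $L=\lceil\log_9(34n)\rceil$. For $q<a\le1$,
\[
\Pr_\mu\Bigl[\sum_jY_j\ge am\Bigr]\le
\min\Bigl\{e^{-m\,d(a\|q)/k^2},\ 2e^{-m\,d(a\|q)/(9Lk)}\Bigr\}.
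\]
\end{corollary}
\begin{proof}
Let $A$ be the event in question, which we may take to be nonempty, and let
$\nu=\mu(\cdot\mid A)$. Then $\KL(\nu\|\mu)=\ln(1/\mu(A))$. Data processing and
convexity give $\sum_j\KL(\nu_{T_j}\|\mu_{T_j})\ge m\,d(a\|q)$, so the first bound
follows from Theorem~\ref{thm:forest}(b). For the second it suffices to show that
the same sum is at most $9Lk\,\KL(\nu\|\mu)+k$. This is trivial if $k\ge m$.
Otherwise apply Theorem~\ref{thm:rdt} to a uniformly random $T_j$, with $\eta=k/m$
and $\Delta^\nu\le\eta n$.
\end{proof}

A few remarks:
\begin{itemize}
\item Theorem~\ref{thm:forest} does not involve $n$ or the depth. In
Theorem~\ref{thm:rdt} the cost of the tree matters only through its logarithm.
\item The hypotheses are needed only on the support of $\nu$. The application in
Section~\ref{sec:rounds} depends on this.
\item For fixed sets of variables, (b) follows from (a), with constant $k$, by
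enlarging the sets until each variable is covered exactly $k$ times. Trees cannot
be padded in this way, because no tree knows how many others read a given
variable. Most of our work goes into this difficulty.
\item Section~\ref{subsec:heavy} gives a version with no hypothesis on $\delta_i(x)$.
\end{itemize}

Here is an example. Put a two-sided diagonal mirror, in a random one of its two
positions, in each cell of an $\ell\times\ell$ grid, and shine a ray into each of
the $4\ell$ boundary edges. Following a ray is a decision tree, which may read a
constant fraction of the mirrors. Different rays meet the mirrors in different
orders. Each side of a mirror lies on one trajectory, which has at most two ends,
so this is an adaptive read-$4$ family. Hence, whatever properties of the
individual rays one counts, the count exceeds its mean by $4\epsilon\ell$ with
probability at most $e^{-\epsilon^2\ell/2}$.

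\subsubsection{Read-$k$ inequalities --- comparison with previous work.}
When each tree reads a fixed set, Theorem~\ref{thm:forest}(a) is Shearer's
inequality~\cite{CGFS}. In that case the H\"older inequality of Finner~\cite{Finner}
and the tail bound of Gavinsky, Lovett, Saks and Srinivasan~\cite{GLSS} hold with
$k$ where we have $k^2$. The deduction of Corollary~\ref{cor:chernoff} from an
entropy inequality is the one in~\cite{GLSS}. Dinur, Keller and Marmor~\cite{DKM}
use an analogue of Shearer's inequality for permutations, again against
non-adaptive algorithms.

For decision trees, the earlier bounds we know of lose a power of the depth, or
apply only to low Fourier levels. Beck, Impagliazzo and Lovett~\cite{BIL} and
Alekseev, G\"o\"os, Myasnikov, Riazanov and Sokolov~\cite{AGMRS} prove
concentration for families of trees under bounds on the reading probabilities,
with deviations polynomial in the depth. Schramm and Steif~\cite{SS} bound the
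Fourier weight at level $j$ by $j\max_i\delta_i$. If $F$ is the expected output of
an RDT with outputs in $[-1,1]$ and $\delta_i(x)\le\eta$ everywhere, then the
Efron--Stein inequality gives $\Var[F]=O(\eta\,\Delta^\mu)$. This is useless once
the cost exceeds $1/\eta$, whereas Corollary~\ref{cor:var} gives
$O(\eta\log(2n/\eta))$ at any cost.

Our proof borrows three ideas. Running several trees in succession and adding up
what they learn was used by Fischer, Goldhirsh and Lachish~\cite{FGL} against
adaptive testers. Averaging the chain rule over a random order of revelation is
familiar from Radhakrishnan's proof of Bregman's theorem~\cite{Rad}. Extrapolation
by Blaschke products is a classical device from the M\"untz--Sz\'asz theory. We
have not seen them combined, and the theorems above are new as far as we know.

\section{Lower bounds for algorithms with few rounds}\label{sec:rounds}

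This section applies Theorem~\ref{thm:rdt} to randomized decision tree complexity.
The theorem itself is proved in Section~\ref{sec:main}.

\subsection{History.}
A function is \emph{transitive} if its automorphism group acts transitively on the
variables. Properties of $v$-vertex graphs are transitive, with $n=\binom v2$. The
Yao--Karp conjecture~\cite{Yao77,SW} says that every nontrivial monotone graph
property has randomized complexity $\Omega(v^2)$.

Yao~\cite{Yao87} proved the first superlinear bound. King~\cite{King} obtained the
exponent $5/4$ and Hajnal~\cite{Hajnal} obtained $4/3$, to which Chakrabarti and
Khot~\cite{CK} added a logarithmic factor. Friedgut, Kahn and
Wigderson~\cite{FKW} and OSSS~\cite{OSSS} gave bounds that improve as the critical
probability approaches $0$ or $1$. The record is now $\Omega(v^{3/2})$, due to Sun
and Wang~\cite{SunWang}. For general monotone transitive functions the bound to
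compare with is the $\Omega(n^{2/3})$ of OSSS. There a linear bound is false, since
the recursive AND--OR tree has randomized complexity $O(n^{0.754})$~\cite{SW}.

The algorithms that achieve such savings are highly sequential. An
\emph{$r$-round} DDT queries $r$ sets of variables in turn, choosing each set in
the light of the earlier answers. An $r$-round RDT is a distribution over these.
For $r=1$ a linear lower bound follows from the usual Shearer inequality. We know
of no earlier near-linear bound that covers all monotone graph properties and any
constant $r$.

\subsection{Our lower bound.}
Let $\mu_p$ be the product measure in which each bit is $1$ with probability $p$.

\begin{theorem}\label{thm:rounds}
Let $n\ge100$, and let $f:\bits^n\to\bits$ be transitive and balanced under
$\mu=\mu_p$. Let $\CalT$ be an $r$-round RDT whose output differs from $f(x)$ with
probability at most $1/3$, over its coins and $x\sim\mu$. Then
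\[
\Delta^\mu\ge\frac{n}{76\,(10\ln n)^{2r-1}}.
\]
In particular, any $r$-round algorithm that decides a nontrivial monotone property
of $v$-vertex graphs with error at most $1/3$ makes
$\Omega\bigl(v^2/(20\ln v)^{2r-1}\bigr)$ queries in expectation on some input.
\end{theorem}

\begin{proof}
A nonconstant monotone function is balanced for some $p$, so the second statement
follows from the first.

Compose $\CalT$ with a uniformly random automorphism of $f$. This preserves the
error, the cost and the number of rounds, and it makes
$\E_\mu[\delta_i(x)]=\delta:=\Delta^\mu/n$ for every $i$. A tree that makes no query
errs with probability $1/2$, so $\delta\ge1/(3n)$. Put
\[
\eta_s=(10\ln n)^{2s-2}\,\delta .
\]
We must show that $\eta_r\ge1/(760\ln n)$. We may assume $\eta_r<1$, which forces
$r\le n$.

Let $T^s$ consist of the first $s$ rounds of $T$, and let $\delta_i^s(x)$ be the
probability that $T^s$ reads the $i$th variable on input $x$. Define
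\[
G_s=\{x:\ \delta^t_i(x)\le\eta_t\text{ for all $i$ and all }t\le s\}.
\]
Take $L=\lceil2\ln n\rceil\le3\ln n$, so that $34\cdot9^{-L}n\le\delta\le\eta_s$.
For any $\nu$ supported on $G_s$, Theorem~\ref{thm:rdt} gives
\begin{equation}\label{eq:round}
\E_T\KL(\nu_{T^s}\|\mu_{T^s})\le 27\,\eta_s\ln n\cdot\KL(\nu\|\mu)+\eta_s .
\end{equation}
The left side is the relative entropy between the two laws of the pair consisting
of $T$ and the leaf of $T^s$.

We claim that $\mu(G_s)\ge1-(s-1)n^{-2}$ for $s\le r$. The first round does not
depend on $x$, so $G_1$ is the whole cube. For the step from $s$ to $s+1$, fix $i$
and let
\[
A=\{x\in G_s:\ \delta_i^{s+1}(x)>\eta_{s+1}\}.
\]
It suffices to prove that $\mu(A)<n^{-3}$. Suppose not, and let
$\nu=\mu(\cdot\mid A)$. Then $\KL(\nu\|\mu)\le3\ln n$, so the right side
of~(\ref{eq:round}) is at most $82\,\eta_s\ln^2n$. On the other hand, $T$ and the
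leaf of $T^s$ determine whether $T^{s+1}$ reads the $i$th variable. This event has
probability $q>\eta_{s+1}$ under $\nu$ and $q_0\le\delta$ under $\mu$. Since
$q/q_0\ge e^2$, the left side of~(\ref{eq:round}) is at least
\[
d(q\|q_0)\ge q\ln(q/q_0)-q\ge q>100\,\eta_s\ln^2n .
\]
This contradiction proves the claim. In particular $\mu(G_r)\ge1-1/n$.

Finally let $\nu$ be $\mu$ conditioned on $G_r\cap\{f=1\}$, so that
$\KL(\nu\|\mu)\le\ln3$. By the error bound, conditioning on $f=1$ raises the
probability of the output $1$ by at least $1/6$. Conditioning further on $G_r$
changes that probability by at most $2/n$, which leaves a gain of at least $1/7$.
Pinsker's inequality and~(\ref{eq:round}) with $s=r$ now give
$2/49\le31\,\eta_r\ln n$, as required.
\end{proof}

\subsection{Discussion.}
For graph properties, Theorem~\ref{thm:rounds} gives $v^{2-o(1)}$ when
$r=o(\log v/\log\log v)$. It exceeds $v^{3/2}$ for $r$ up to about
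$\ln v/(4\ln\ln v)$. The bound is uniform in the critical probability, and it holds
on average for the random graph at that probability. It also covers properties of
digraphs and of uniform hypergraphs. Monotonicity served only to find $p$.

Both kinds of loss in the statement are needed in some form. The AND--OR tree shows
that for transitive functions the number of rounds must be restricted. A
logarithmic factor appears already for $r=2$. Take the property of having no
isolated vertex, whose critical probability is $(\ln v+O(1))/v$. First query each
pair with probability $2\ln\ln v/\ln v$, then query all pairs at the vertices for
which no neighbor was found. This algorithm never errs, and it costs
$O(v^2\log\log v/\log v)$ on average.

For larger $r$ the theorem says nothing, and the conjecture itself remains open.

\section{The main inequality}\label{sec:main}

\subsection{Trees, entropy and a quadratic form --- general definitions.}
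Let $X=X_1\times\dots\times X_n$ be finite, let $\mu=\mu_1\times\dots\times\mu_n$
have full support, and let $\mu_{\min}$ be the least of the numbers $\mu_i(a)$. In
a DDT, each internal node $v$ has a label $i_v\in[n]$ and one child for each element
of $X_{i_v}$. No label repeats along a path. We write $x\to v$ if the input $x$
reaches $v$. Throughout, $\nu$ is a distribution on $X$, $\CalT$ is an RDT, and
\[
\CalD=\E_{T\sim\CalT}\KL(\nu_T\|\mu_T).
\]

For a real vector $u$ indexed by $X_i$, write $\bar u=\sum_au(a)$. For $w\ge0$ put
\[
H(w)=\sum_aw(a)\ln\frac{\bar w}{w(a)},\qquad
\Ent(w)=\sum_aw(a)\ln\frac{w(a)}{\bar w\,\mu_i(a)},
\]
where both are $0$ at $w=0$. The two functions are nonnegative and homogeneous of
degree one. Since $\Ent$ is convex, it is subadditive. Since $H$ is concave, it is
superadditive, and hence increasing in each coordinate. Give each internal node
$v$ the vector $w_v(a)=\nu\{x:x\to v,\ x_{i_v}=a\}$. The chain rule then reads
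\begin{equation}\label{eq:chain}
H(\nu_T)=\sum_vH(w_v),\qquad \KL(\nu_T\|\mu_T)=\sum_v\Ent(w_v).
\end{equation}
We ignore nodes with $w_v=0$.

Unlike $H$, the function $\Ent$ is not monotone. As a substitute we compare it with
a quadratic form. For nonzero $w\ge0$ define a seminorm by
\[
\|u\|_w^2=\sum_a\kappa_a(w)\bigl(u(a)-\bar u\,\mu_i(a)\bigr)^2,\qquad
\kappa_a(w)=\int_0^1\frac{(1-s)\,ds}{(1-s)\,\bar w\,\mu_i(a)+s\,w(a)} .
\]

\begin{lemma}\label{lem:form}
Inequalities between vectors being coordinatewise:
\begin{itemize}
\item[(i)] $\|w\|_w^2=\Ent(w)$.
\item[(ii)] If $0\le u\le\beta w$, then $\|u\|_w^2\le\beta\,\Ent(u)$.
\item[(iii)] If $|y|\le u\le w$, then $\|y\|_w^2\le2\,\Ent(u)+8\bar u$.
\end{itemize}
\end{lemma}
\begin{proof}
For $m>0$ and $t\ge0$, Taylor's formula gives
\[
t\ln(t/m)-t+m=(t-m)^2\int_0^1\frac{(1-s)\,ds}{(1-s)m+st}.
\]
Take $t=w(a)$ and $m=\bar w\mu_i(a)$, and sum over $a$ to get (i).

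In the other two parts we may assume $u\ne0$. The weight $\kappa_a$ is decreasing
in its argument and homogeneous of degree $-1$. So in (ii) we have
$\kappa_a(w)\le\beta\kappa_a(u)$, and the claim follows from (i).

For (iii) put $m_a=\bar u\mu_i(a)$. Then $\kappa_a(w)\le\kappa_a(u)\le1/m_a$, and
\[
\bigl(y(a)-\bar y\mu_i(a)\bigr)^2\le(u(a)+m_a)^2\le2(u(a)-m_a)^2+8m_a^2 .
\]
Multiply these bounds, sum over $a$, and use (i).
\end{proof}

\subsection{Theorem and proof.}
The following statement contains Theorems~\ref{thm:forest} and~\ref{thm:rdt}. For
Theorem~\ref{thm:forest}, take $\CalT$ uniform on $T_1,\dots,T_m$. Write
\[
\Delta^\nu_{>\eta}=\E_{x\sim\nu}\ \sum_{i:\ \delta_i(x)>\eta}\delta_i(x)
\]
for the expected number of queries to variables that are read with probability
more than $\eta$.

\begin{theorem}\label{thm:main}
\mbox{}
\begin{itemize}
\item[(a)] If $\delta_i(x)\ge\eta$ for all $i$ and all $x\in\supp\,\nu$, then
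$\E_TH(\nu_T)\ge\eta\,H(\nu)$.
\item[(b)] If $\CalT$ is uniform on a list of $m$ trees, and $\delta_i(x)\le k/m$
for all $i$ and all $x\in\supp\,\nu$, where $k$ is an integer, then
$\CalD\le(k^2/m)\,\KL(\nu\|\mu)$.
\item[(c)] For every $\CalT$, every $0<\eta<1$ and every integer $L\ge2$,
\[
\CalD\le9L\eta\,\KL(\nu\|\mu)+34\cdot9^{-L}\Delta^\nu
+34\Bigl(1+\ln\frac1{\mu_{\min}}\Bigr)\Delta^\nu_{>\eta}.
\]
\end{itemize}
\end{theorem}

The plan is to run independent copies of $\CalT$ one after another. Together they
learn at most $\KL(\nu\|\mu)$, so a typical copy learns little that is new. We then
need to pass from the later copies back to the first. A later copy reads a fresh
variable with a probability that depends on the input, and this distorts what it
sees. However, the distortion is a mixture of geometric sequences in the index of
the copy, and so it can be removed by extrapolation.

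Fix $0\le\gamma<1$ and put $\lambda_i(x)=(1-\gamma)(1-\delta_i(x))$. For an internal
node $v$ of a tree in the support of $\CalT$, and for $j\ge0$, define
\[
w_{v,j}(a)=\sum_{x\to v,\ x_{i_v}=a}\nu(x)\,\lambda_{i_v}(x)^j .
\]
Thus $w_{v,0}=w_v$. Every $x$ in this sum has $\delta_{i_v}(x)>0$.

\begin{lemma}\label{lem:repeat}
We have
\[
\sum_{j\ge0}\E_T\sum_v\Ent(w_{v,j})\le\KL(\nu\|\mu).
\]
If $\gamma=0$ and $\delta_i(x)>0$ for all $i$ and all $x\in\supp\,\nu$, then also
$\sum_{j\ge0}\E_T\sum_vH(w_{v,j})\ge H(\nu)$.
\end{lemma}
\begin{proof}
Build a random tree $S$ in stages $0,1,\dots,J-1$. Stage $j$ runs a tree
$T^{(j)}\sim\CalT$ and then reads each variable with probability $\gamma$. All these
choices are independent and are made in advance. Variables that are already known
are not queried again, so $S$ is a DDT.

Fix $j$, the tree $T^{(j)}$, and an internal node $v$ of it. Consider the nodes of
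$S$ at which stage $j$ makes the query of $v$. The sets of inputs reaching them are
disjoint. Their union consists of those $x\to v$ for which $i_v$ was not read in an
earlier stage. Let $w$ be the sum of the vectors of these nodes. On a given input
$x$, the earlier stages miss $i_v$ with probability $\lambda_{i_v}(x)^j$. Therefore
the expectation of $w$ over the earlier stages is $w_{v,j}$.

By subadditivity and Jensen's inequality, these nodes contribute at least
$\Ent(w_{v,j})$ in expectation to the second sum in~(\ref{eq:chain}) for $S$. The
other nodes of $S$ contribute nonnegative terms, and
$\KL(\nu_S\|\mu_S)\le\KL(\nu\|\mu)$. Sum over $v$ and $j$, and let $J\to\infty$, to
get the first inequality.

Likewise, these nodes contribute at most $H(w_{v,j})$ in expectation to $H(\nu_S)$.
When $\gamma=0$, every internal node of $S$ is of this kind. With probability
tending to $1$, the tree $S$ reads all variables on every input in $\supp\,\nu$.
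Hence $\E H(\nu_S)\to H(\nu)$, which gives the second inequality.
\end{proof}

Next comes the extrapolation step. Abbreviate $\|\cdot\|_{w_v}$ to $\|\cdot\|_v$.

\begin{lemma}\label{lem:extrap}
Let $0<\beta<1$, and suppose that $\lambda_i(x)\le\beta$ whenever $x\in\supp\,\nu$
and $\delta_i(x)>0$. Given $\zeta_1,\dots,\zeta_L\in[0,1)$, put
\[
B(z)=\prod_{l=1}^L\frac{z-\zeta_l}{1-\zeta_lz},\qquad
y_v(a)=\sum_{x\to v,\ x_{i_v}=a}\nu(x)\,B\bigl(\lambda_{i_v}(x)/\sqrt\beta\,\bigr).
\]
Then
\[
\sqrt{\CalD}\le\sqrt{(1-B(0)^2)\,\KL(\nu\|\mu)}
+\Bigl(\E_T\sum_v\|y_v\|_v^2\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
Expand $1-B(0)B(z)=\sum_{j\ge0}g_jz^j$. The series converges absolutely on the
closed unit disc. On the unit circle $B$ has modulus $1$ and mean $B(0)$, so
Parseval's identity gives $\sum_jg_j^2=1-B(0)^2$.

Put $u_{v,j}=\beta^{-j/2}w_{v,j}$. Substitute
$z=\lambda_{i_v}(x)/\sqrt\beta\in[0,1)$ in the series and sum against $\nu$. This
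yields the identity
\[
w_v=\sum_{j\ge0}g_j\,u_{v,j}+B(0)\,y_v .
\]
Since $w_{v,j}\le\beta^jw_v$, Lemma~\ref{lem:form}(ii) gives
$\|u_{v,j}\|_v^2\le\Ent(w_{v,j})$. By Lemma~\ref{lem:form}(i), the triangle
inequality and Cauchy--Schwarz,
\[
\sqrt{\Ent(w_v)}\le\Bigl((1-B(0)^2)\sum_j\Ent(w_{v,j})\Bigr)^{1/2}+\|y_v\|_v .
\]
Take the $\ell_2$ norm over $v$ and $T$, and apply~(\ref{eq:chain}) and
Lemma~\ref{lem:repeat}.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:main}:}
(a) We may assume $\eta>0$. Take $\gamma=0$. Then $w_{v,j}\le(1-\eta)^jw_v$, and
monotonicity of $H$ gives $H(w_{v,j})\le(1-\eta)^jH(w_v)$. By
Lemma~\ref{lem:repeat} and~(\ref{eq:chain}),
\[
H(\nu)\le\sum_{j\ge0}(1-\eta)^j\,\E_TH(\nu_T)=\frac1\eta\,\E_TH(\nu_T).
\]

(b) Since $\CalD\le\KL(\nu\|\mu)$ always, we may assume $1\le k^2<m$. Take
$\gamma=0$ and $\beta=1-1/m$. The relevant values of $\lambda_i(x)$ are $1-c/m$ for
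$c=1,\dots,k$. Choose the zeros $\zeta_c=(1-c/m)/\sqrt\beta$, so that every $y_v$
vanishes. Because
\[
\Bigl(1-\frac cm\Bigr)^2-\Bigl(1-\frac1m\Bigr)\Bigl(1-\frac{2c-1}m\Bigr)
=\frac{(c-1)^2}{m^2}\ge0,
\]
we have $\zeta_c^2\ge1-(2c-1)/m$. Hence $1-B(0)^2\le\sum_c(2c-1)/m=k^2/m$, and
Lemma~\ref{lem:extrap} gives the claim.

(c) Take $\gamma=\eta$ and $\beta=1-\eta$, and write $\rho=\sqrt\beta$. Put all $L$
zeros at $\rho^2$. Then $1-B(0)^2=1-(1-\eta)^{2L}\le2L\eta$.

If $\delta_i(x)\le\eta$, the point $z=\lambda_i(x)/\rho$ lies in $[\rho^3,\rho]$. The
map $z\mapsto(z-\rho^2)/(1-\rho^2z)$ is increasing. At the two ends of this interval
it takes the values
\[
-\frac{\rho^2}{1+\rho+\rho^2+\rho^3+\rho^4}\ge-\frac15
\qquad\text{and}\qquad
\frac{\rho}{1+\rho+\rho^2}\le\frac13 .
\]
So $|B(z)|\le3^{-L}$ for these inputs. For all other inputs $|B(z)|\le1$.

Split $y_v=y_v'+y_v''$ accordingly. Then $|y_v'|\le3^{-L}w_v$ and $|y_v''|\le h_v$,
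where $h_v\le w_v$ is the part of $w_v$ that comes from inputs with
$\delta_{i_v}(x)>\eta$. Note that
\[
\E_T\sum_v\bar w_v=\Delta^\nu,\qquad
\E_T\sum_v\bar h_v=\Delta^\nu_{>\eta},\qquad
\Ent(h_v)\le\bar h_v\ln\frac1{\mu_{\min}} .
\]
Lemma~\ref{lem:extrap}, with Lemma~\ref{lem:form}(iii) applied to $3^Ly_v'$ and to
$y_v''$, now gives
\[
\sqrt\CalD\le\sqrt{2L\eta\,\KL(\nu\|\mu)}+3^{-L}\sqrt{2\CalD+8\Delta^\nu}
+\sqrt{\bigl(8+2\ln(1/\mu_{\min})\bigr)\Delta^\nu_{>\eta}} .
\]
The middle term is at most $\frac{\sqrt2}9\sqrt\CalD+3^{-L}\sqrt{8\Delta^\nu}$. Move
its first part to the left and square. The result follows because
$3/(1-\sqrt2/9)^2<4.25$.\hfill$\Box$

\subsection{Corollaries.}
Taking $\nu$ uniform on a set in Theorem~\ref{thm:forest}(a) gives an adaptive
Loomis--Whitney inequality.

\begin{corollary}
Let $A\subseteq X$, and suppose that on every input in $A$ each variable is read by
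at least $k$ of $T_1,\dots,T_m$. If the inputs in $A$ reach $N_j$ leaves of $T_j$,
then $|A|^k\le\prod_jN_j$.
\end{corollary}

Part (b) gives a H\"older inequality and a variance bound.

\begin{corollary}
Let the real functions $h_1,\dots,h_m$ be computed by an adaptive read-$k$ family.
Then under $\mu$,
\[
\E\Bigl[\prod_j|h_j|\Bigr]\le\prod_j\|h_j\|_{k^2}
\qquad\text{and}\qquad
\Var\Bigl[\sum_jh_j\Bigr]\le k^2\sum_j\Var[h_j].
\]
\end{corollary}
\begin{proof}
Let $Z=\E\prod_j|h_j|$, which we may assume is positive, and let $\nu$ have density
$\prod_j|h_j|/Z$ with respect to $\mu$. Theorem~\ref{thm:main}(b) and the Gibbs
variational principle give
\[
\ln Z=\sum_j\E_\nu\ln|h_j|-\KL(\nu\|\mu)
\le\sum_j\Bigl(\E_\nu\ln|h_j|-\frac{\KL(\nu_{T_j}\|\mu_{T_j})}{k^2}\Bigr)
\le\sum_j\ln\|h_j\|_{k^2}.
\]
For the second bound, assume that each $h_j$ has mean zero and let $g=\sum_jh_j$.
Let $P_j$ be conditional expectation given the leaf of $T_j$. Apply
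Theorem~\ref{thm:main}(b) to $\nu=(1+sg)\mu$ and compare the terms of order $s^2$ as
$s\to0$. This gives $\sum_j\|P_jg\|_2^2\le k^2\|g\|_2^2$. Hence
\[
\|g\|_2^2=\sum_j\E[h_j\,P_jg]\le k\,\|g\|_2\Bigl(\sum_j\|h_j\|_2^2\Bigr)^{1/2},
\]
which is the claim.
\end{proof}

\subsection{When some variables are read often.}\label{subsec:heavy}
Theorem~\ref{thm:main}(c) makes no assumption on the tree. We use it to bound the
variance of the output by the extent to which several runs overlap. Let $\mu$ be
uniform on $\bits^n$. Then $S_k=\E_\mu\sum_i\delta_i(x)^k$ is the expected number of
variables read by all of $k$ independent runs on one random input.

\begin{corollary}\label{cor:var}
Let $\CalT$ have outputs in $[-1,1]$, let $F(x)$ be its expected output on $x$, and
let $0<\eta<1$. Suppose either that $\delta_i(x)\le\eta$ everywhere, or that
$S_k\le\eta^{k+1}$ for some $k\ge1$. Then $\Var[F]=O(\eta\log(2n/\eta))$, with an
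absolute implied constant.
\end{corollary}
\begin{proof}
Write $V=\Var[F]$, and let $\nu$ have density $1+(F-\E F)/2\in[0,2]$. Then
$\KL(\nu\|\mu)\le V/4$ and $\E_\nu F-\E_\mu F=V/2$. Pinsker's inequality therefore
gives $V^2\le8\CalD$. Under the first hypothesis $\Delta^\nu_{>\eta}=0$. Under the
second, $\Delta^\nu_{>\eta}\le2\eta^{1-k}S_k\le2\eta^2$. Choose
$L=O(\log(2n/\eta))$ with $9^{-L}n\le\eta^2$. Theorem~\ref{thm:main}(c) gives
$V^2\le18L\eta V+O(\eta^2)$, and so $V=O(L\eta)$.
\end{proof}

\subsection{Tightness of the inequality.}
Theorem~\ref{thm:main}(a) is an equality whenever $\nu$ is a product measure and
$\delta_i(x)$ is identically $\eta$.

In Theorem~\ref{thm:forest}(b) the constant cannot be less than $k$, as $k$ copies
of a tree that reads everything show. The constant $k$ is correct when each
variable is read \emph{exactly} $k$ times. Indeed, if $\delta_i(x)=\eta$ throughout
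$\supp\,\nu$, then part (a) gives
\[
\CalD=\eta\,\E_{x\sim\nu}\ln\frac1{\mu(x)}-\E_TH(\nu_T)\le\eta\,\KL(\nu\|\mu).
\]

The hypothesis of Theorem~\ref{thm:rdt} cannot be weakened to a bound on the average
of $\delta_i(x)$. Take the balanced function $f$ of~\cite{BSW} and its zero-error
tree, and let $\nu=\mu(\cdot\mid f=1)$. Each $\delta_i(x)$ has average
$O(n^{-1/3}\log n)$ under both $\mu$ and $\nu$. Yet the leaf determines $f$, so
$\CalD=\KL(\nu\|\mu)=\ln2$.

\section{Questions for Future Work}
\begin{itemize}
\item Can $k^2$ in Theorem~\ref{thm:forest}(b) be replaced by $O(k)$, or by $k$
itself? We know of no example that needs more than $k$.
\item Is the exponential dependence on $r$ in Theorem~\ref{thm:rounds} necessary? A
loss of $(\log n)^{O(\log r)}$ would extend the bound $n^{1-o(1)}$ to
$n^{o(1/\log\log n)}$ rounds.
\item The proof of Theorem~\ref{thm:rounds} uses only transitivity on the edges. Can
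the full symmetry of a graph property keep the probabilities $\delta_i^s(x)$ small,
under a suitable distribution, for any number of rounds? This would prove the
Yao--Karp conjecture up to a factor $v^{o(1)}$.
\end{itemize}

\end{document}
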